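# Subspaces of quotients of $C(K)$ for countable $K$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Banach space with separable dual is isometric to a subspace of a quotient of $C(K)$ for some countable compact $K$. In particular $\ell_2$ embeds into a quotient of $C(\omega^\omega)$. Quotients of these spaces therefore need not be $c_0$-saturated, which answers a question of Odell and Rosenthal. For each countable $\xi\ge1$ we also construct a single quotient of $C(\omega^{\omega^\xi})$, with dual isomorphic to $\ell_1$, that contains every separable space of Szlenk index at most $\omega^\xi$. Every subspace of it that does not contain $c_0$ has index at most $\omega^\xi$.

## §0. Introduction

If $K$ is countable and compact then $C(K)^*=\ell_1(K)$, so every subspace of a quotient of $C(K)$ has a separable dual. We show that there is no other restriction. Write $C(\gamma)$ for the space of continuous functions on the ordinal interval $[0,\gamma]$, and $Sz(X)$ for the Szlenk index of $X$.

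**Theorem A.** *Let $1\le\xi<\omega_1$ and let $X$ be a separable Banach space with $Sz(X)\le\omega^\xi$. Then $X$ is isometric to a subspace of a quotient $E$ of $C(\omega^{\omega^\xi})$ such that $E^*$ is isomorphic to $\ell_1$.*

For countable $K$ the space $C(K)$ is $c_0$-saturated, that is, each of its infinite dimensional subspaces contains $c_0$ [PS]. Whether the same holds for its quotients is asked in [O] and [R]; see also [G1]. The question was open already for $C(\omega^\omega)$. Theorem A settles it for every $K$.

**Corollary.**

a) *$X^*$ is separable if and only if $X$ is isometric to a subspace of a quotient (equivalently, to a quotient of a subspace) of $C(K)$ for some countable compact $K$.*

b) *Every separable superreflexive space, for instance $\ell_p$ or $L_p[0,1]$ with $1<p<\infty$, is isometric to a subspace of a quotient of $C(\omega^\omega)$.*

c) *Let $K$ be infinite, countable and compact. All quotients of $C(K)$ are $c_0$-saturated if and only if $C(K)$ is isomorphic to $c_0$.*

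The positive half of c) is due to Johnson and Zippin [JZ], who embedded every quotient of $c_0$ into $c_0$. Odell [O] proved that quotients of the Schreier space are $c_0$-saturated. On the other side, Alspach [A] found a quotient of $C(\omega^\omega)$ that embeds into no $C(\gamma)$ with $\gamma<\omega_1$. Leung [Le] and Gasparis [G1], [G2] constructed $c_0$-saturated, and even isomorphically polyhedral, spaces with reflexive quotients such as $\ell_2$. Argyros and Raikoftsalis [AR] showed that every separable reflexive space is a quotient of a $c_0$-saturated space. That a space with separable dual embeds into some isomorphic predual of $\ell_1$ is a theorem of Freeman, Odell and Schlumprecht [FOS]; Theorem A gives a different proof.

If isomorphic embeddings are allowed, one quotient serves for all $X$. Moreover the ordinal in Theorem A is the correct one.

**Theorem B.** *Let $1\le\xi<\omega_1$.*

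a) *There is a quotient $U_\xi$ of $C(\omega^{\omega^\xi})$, with $U_\xi^*$ isomorphic to $\ell_1$, that contains an isomorphic copy of every separable $X$ with $Sz(X)\le\omega^\xi$.*

b) *If $X$ does not contain $c_0$ and embeds into a quotient of $C(\omega^{\omega^\xi})$, then $Sz(X)\le\omega^\xi$.*

Thus a separable space not containing $c_0$ embeds into $U_\xi$ exactly when its Szlenk index is at most $\omega^\xi$. Universal spaces with separable dual for these classes were constructed earlier, by other methods, in [DF], [FOSZ] and [C].

The method shares its use of Schreier-type families with the proof of [OS, Theorem 2.1]. There Odell and Schlumprecht code the dual ball by the family of finite sets on which a single functional is large. They compare this family with the Schreier classes of [AA] by an induction that runs through all countable ordinals with no loss in the constant. An argument of Bourgain [B] then produces an infinite branch. We use the other side of the same alternative. If $X^*$ is separable, the finite sets of places at which a functional makes a large move form a family of countable order, and a loss-free induction again controls it. Such a family is a countable compact space, and from these spaces we build $K$.

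The closest earlier result is a lemma of Zippin [Z]. It places a space with separable dual inside some $C(F)$ so that its unit ball lies within $\varepsilon$ of a copy of $C(\gamma)$, where $\gamma$ is countable and depends on $\varepsilon$. Proposition 3.1 below is a version of that lemma. The additional step is to use all values of $\varepsilon$ at once.

That step is carried out in §2. Theorem A and the Corollary are proved in §3, and the two parts of Theorem B in §4 and §5.

We have no intrinsic description of all subspaces of quotients of $C(\omega^{\omega^\xi})$.

**Problem.** Does every quotient of $C(\omega^{\omega^\xi})$ embed into $U_\xi$?

## §1. Preliminaries

Scalars are real, subspaces are closed, and $X$ always denotes an infinite dimensional Banach space. Quotients carry the quotient norm. If $N\subseteq Z\subseteq Y$ then $Z/N$ is a subspace of $Y/N$, and every subspace of $Y/N$ has this form. So subspaces of quotients and quotients of subspaces are the same spaces.

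The natural (Hessenberg) sum of ordinals is written $\alpha\oplus\beta$. It is strictly increasing in each variable, and $\alpha\oplus\beta<\omega^\xi$ whenever $\alpha,\beta<\omega^\xi$. The Cantor–Bendixson derivatives of a compact metrizable space $K$ are written $K^{(\alpha)}$. The following facts about them are standard.

**Proposition 1.1.**

1) *If $K$ is the union of closed sets $K_1,\dots,K_n$, then $K^{(\alpha)}=\bigcup_iK_i^{(\alpha)}$.*

2) *If $\psi$ is continuous on $K$, then $\psi(K)^{(\alpha)}\subseteq\psi(K^{(\alpha)})$.*

3) *If $K^{(\omega^\xi)}=L^{(\omega^\xi)}=\emptyset$, then $(K\times L)^{(\omega^\xi)}=\emptyset$.*

**Theorem 1.2.**

1) [MS] *Every nonempty countable compact $K$ is homeomorphic to some $[0,\gamma]$ with $\gamma<\omega_1$. If $\beta<\omega_1$ and $K^{(\beta)}$ has at most one point, we may take $\gamma\le\omega^\beta$.*

2) [BP2] *For $\omega\le\alpha\le\gamma<\omega_1$, the spaces $C(\alpha)$ and $C(\gamma)$ are isomorphic if and only if $\gamma<\alpha^\omega$.*

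**Definition 1.3.** Let $L$ be a weak$^*$ compact subset of a dual space and let $\varepsilon>0$. Then $s_\varepsilon(L)$ is the set of points of $L$ all of whose relative weak$^*$ neighborhoods have norm diameter greater than $\varepsilon$. Put $s^0_\varepsilon(L)=L$ and $s^{\alpha+1}_\varepsilon(L)=s_\varepsilon(s^\alpha_\varepsilon(L))$, and take intersections at limit ordinals. We write $Sz(X)\le\beta$ if $s^\beta_\varepsilon(B_{X^*})=\emptyset$ for all $\varepsilon>0$.

The sets $s^\alpha_\varepsilon(L)$ are compact and increase with $L$. The definition applies in particular to compact subsets of the cube $[-1,1]^{\mathbb N}\subseteq\ell_\infty$, where the weak$^*$ topology is the product topology.

**Theorem 1.4.**

1) (See [La].) *$Sz$ is an isomorphic invariant. A separable $X$ has separable dual if and only if $Sz(X)\le\omega^\xi$ for some $\xi<\omega_1$. If $X$ is superreflexive then $Sz(X)\le\omega$.*

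2) [Sa] *If $\xi<\omega_1$ and $\gamma<\omega^{\omega^\xi}$, then $Sz(C(\gamma))\le\omega^\xi$.*

3) [Sc] *If $X^*$ is separable, then $X$ embeds into a space $W$ with a shrinking basis and $Sz(W)=Sz(X)$.*

Part 3) is used only in §4.

## §2. Towers of countable compacta

**Definition 2.1.** A *tower* consists of a compact space $F$, countable compact spaces $H_j$ for $j\ge1$, and continuous surjections $q_j:F\to H_j$ and $p_j:H_{j+1}\to H_j$ with $q_j=p_jq_{j+1}$.

Given a tower, let $V=(\sum_jC(H_j))_{c_0}$ and define
$$S:V\to C(F),\qquad S(w)=\sum_{j\ge1}2^{-j}\,w_j\circ q_j .$$
The *space of the tower* is $E=S(V)$, with the norm $\|y\|_E=\inf\{\|w\|:Sw=y\}$.

Thus $E$ is isometric to $V/\ker S$, and $\|y\|_\infty\le\|y\|_E$. This is an approximation space of the classical kind; see [P].

**Proposition 2.2.** *Let $E$ be the space of a tower.*

1) *If $\beta<\omega_1$ and $H_j^{(\beta)}=\emptyset$ for all $j$, then $E$ is isometric to a quotient of $C(\omega^\beta)$.*

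2) *$E^*$ is $4$-isomorphic to $\ell_1(\Delta)$ for a countable set $\Delta$.*

*Proof.* 1) Let $K$ be the one point compactification of the disjoint union of the spaces $H_j\times\{-1,1\}$. Then $K^{(\beta)}$ has at most one point. By Theorem 1.2 and Tietze's theorem, $C(K)$ is isometric to a quotient of $C(\omega^\beta)$.

For $f\in C(K)$ and $h\in H_j$ put $w_j(h)=\frac12(f(h,1)-f(h,-1))$. The map $f\mapsto w$ takes the unit ball of $C(K)$ onto that of $V$. Hence $V$, and with it $E$, is isometric to a quotient of $C(\omega^\beta)$.

2) We have $E^*=(\ker S)^\perp\subseteq(\sum_j\ell_1(H_j))_{\ell_1}$. We claim that $\nu=(\nu_j)$ annihilates $\ker S$ if and only if
$$\sum_{h'\in p_j^{-1}(h)}\nu_{j+1}(h')=\tfrac12\nu_j(h)\qquad(j\ge1,\ h\in H_j).\tag{1}$$

For $g\in C(H_j)$, the vector with $w_j=g$, $w_{j+1}=-2g\circ p_j$ and all other entries $0$ lies in $\ker S$. So (1) is necessary.

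Conversely assume (1) and let $Sw=0$. Define $y_n\in C(H_n)$ by $y_n\circ q_n=\sum_{j\le n}2^{-j}w_j\circ q_j$. Since $Sw=0$ and $q_n$ is onto, $\|y_n\|_\infty\le2^{-n}\|w\|$. By (1),
$$\Big|\sum_{j\le n}\nu_j(w_j)\Big|=2^n|\nu_n(y_n)|\le\|\nu_n\|\,\|w\|\longrightarrow0 .$$
This proves the claim.

Choose maps $\sigma_j:H_j\to H_{j+1}$, not necessarily continuous, with $p_j\sigma_j$ the identity. Let $\Delta$ be the disjoint union of $H_1$ and the sets $H_{j+1}\setminus\sigma_j(H_j)$. Given the values of $\nu$ on $\Delta$, forming an arbitrary element of $\ell_1(\Delta)$, equation (1) determines the remaining values recursively, and
$$\|\nu_{j+1}\|\le\tfrac12\|\nu_j\|+2\|\nu_{j+1}|_\Delta\| .$$
Since $\nu_1=\nu_1|_\Delta$, summation gives $\sum_{j\le n}\|\nu_j\|\le4\|\nu|_\Delta\|$ for all $n$. So restriction to $\Delta$ maps $E^*$ onto $\ell_1(\Delta)$, and $\|\nu|_\Delta\|\le\|\nu\|\le4\|\nu|_\Delta\|$. $\square$

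The next proposition produces the embeddings.

**Proposition 2.3.** *Let $E$ be the space of a tower and let $\varphi:F\to B_{X^*}$ be weak$^*$ continuous. Assume that*
$$q_j(u)=q_j(v)\ \Longrightarrow\ \|\varphi(u)-\varphi(v)\|\le4^{-j}\qquad(j\ge1).\tag{2}$$
*Then $(Jx)(u)=\varphi(u)(x)$ defines a linear map $J:X\to E$, and*
$$\sup_{u\in F}|\varphi(u)(x)|\le\|Jx\|_E\le\|x\| .$$

*Proof.* Let $\|x\|=r<1$ and $y=Jx\in C(F)$. It suffices to show that $y\in E$ and $\|y\|_E\le1$. Put $A_j=\{g\circ q_j:g\in C(H_j)\}$, so that $A_1\subseteq A_2\subseteq\cdots$.

*Step 1. For each $j$ there is $g_j\in A_j$ with $\|y-g_j\|_\infty\le4^{-j}$.*

By (2), for each $h\in H_j$ there is a constant $c_h$ with $|y-c_h|\le\frac124^{-j}$ on $q_j^{-1}(h)$. The image under $q_j$ of the set $\{|y-c_h|\ge4^{-j}\}$ is compact and misses $h$. Hence some clopen neighborhood of $h$ is disjoint from it. Cover $H_j$ by finitely many of these neighborhoods, make them disjoint, and use the corresponding constant on each piece.

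*Step 2. There are $w_j\in A_j$ with $\|w_j\|_\infty\le1$, $\|w_j\|_\infty\to0$ and $y=\sum_j2^{-j}w_j$.*

Put $y_0=0$. For $j\ge 1$ let $y_j(u)$ be the point of the interval $[y_{j-1}(u)-2^{-j},\,y_{j-1}(u)+2^{-j}]$ nearest to $g_j(u)$. Then $y_j\in A_j$, and $w_j=2^j(y_j-y_{j-1})$ has norm at most $1$. At every point of $F$,
$$|y-y_j|\le\max\{|y-y_{j-1}|-2^{-j},\,4^{-j}\}.\tag{3}$$
This is clear where $y_j=g_j$. Elsewhere we may assume by symmetry that $y_j=y_{j-1}+2^{-j}<g_j$. If $y\ge y_j$ then $|y-y_j|=|y-y_{j-1}|-2^{-j}$. If $y<y_j$ then $|y-y_j|\le g_j-y\le4^{-j}$.

Since $\|y\|_\infty\le r$, and $4^{-(j-1)}\le2^{-j}$ for $j\ge2$, induction using (3) gives
$$\|y-y_j\|_\infty\le\max\{r-1+2^{-j},\,4^{-j}\}\qquad(j\ge1).$$
As $r<1$, the right side equals $4^{-j}$ for large $j$. Thus $y_j\to y$, and for large $j$ we have $\|w_j\|_\infty\le2^j(4^{-j}+4^{-j+1})$, which tends to $0$. This proves Step 2 and the proposition. $\square$

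**Remark 2.4.** In general $g_j$ cannot be chosen to depend linearly on $x$. If $\varphi$ is onto, a linear choice would embed $X$ into $C(H_j)$, which is $c_0$-saturated.

## §3. Isometric embeddings

The tower for Theorem A comes from the following version of Zippin's lemma. Note that the error $2\varepsilon$ does not depend on $\beta$.

**Proposition 3.1.** *Let $L\subseteq[-1,1]^{\mathbb N}$ be compact, let $\varepsilon>0$ and $\beta<\omega_1$, and suppose that $s^\beta_\varepsilon(L)=\emptyset$. Then there is a countable compact $K\subseteq[-1,1]^{\mathbb N}$ with $K^{(\beta)}=\emptyset$ such that for every $f\in L$ some $g\in K$ satisfies $\|f-g\|_\infty\le2\varepsilon$.*

*Proof.* We use induction on $\beta$. If $\beta=0$, take $K=\emptyset$. If $\beta$ is a limit ordinal, compactness gives $s^\alpha_\varepsilon(L)=\emptyset$ for some $\alpha<\beta$, and the inductive hypothesis applies.

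Let $\beta=\alpha+1$. Every point of $L$ has a closed neighborhood in $L$ that meets $s^\alpha_\varepsilon(L)$ in a set which is empty or has diameter at most $\varepsilon$. Finitely many of these neighborhoods cover $L$, and by Proposition 1.1 it is enough to treat each of them. So we may assume that $s^\alpha_\varepsilon(L)$ has diameter at most $\varepsilon$. By the inductive hypothesis we may also assume that it contains a point $h$.

For $n\ge1$ put
$$L_n=\{f\in L:\ |f(t)-h(t)|\le2\varepsilon\text{ for }t<n,\ \ |f(n)-h(n)|\ge2\varepsilon\}.$$
Every $f\in L$ with $\|f-h\|_\infty>2\varepsilon$ lies in some $L_n$. Each $L_n$ is compact and disjoint from $s^\alpha_\varepsilon(L)$, so $s^\alpha_\varepsilon(L_n)=\emptyset$.

Let $K_n$ be given by the inductive hypothesis for $L_n$ and $\alpha$. In each element of $K_n$ replace the coordinates $t<n$ by those of $h$, and call the resulting set $K_n'$. It is a continuous image of $K_n$, so it is compact and $(K_n')^{(\alpha)}=\emptyset$. By the definition of $L_n$, every $f\in L_n$ is still within $2\varepsilon$ of a point of $K'_n$.

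Let $K=\{h\}\cup\bigcup_nK_n'$. The sets $K_n'$ converge to $h$ in the product topology, so $K$ is compact. Every point of $K$ other than $h$ has a neighborhood that misses $h$ and meets only finitely many $K_n'$. Therefore $K^{(\alpha)}\subseteq\{h\}$ and $K^{(\beta)}=\emptyset$. $\square$

*Proof of Theorem A.* Let $(x_t)$ be dense in $B_X$. The map $x^*\mapsto(x^*(x_t))_t$ is an isometry and a weak$^*$ homeomorphism of $B_{X^*}$ onto a compact set $L\subseteq[-1,1]^{\mathbb N}$. We identify these two sets.

Apply Proposition 3.1 with $\beta=\omega^\xi$ and $\varepsilon=4^{-j-1}$ to obtain $K_j$. Let
$$F=\Big\{(f,g_1,g_2,\dots)\in L\times\prod_jK_j:\ \|f-g_j\|_\infty\le\tfrac124^{-j}\text{ for all }j\Big\}.$$
This set is compact, and the projection $\varphi:F\to L$ is onto. Put $q_j(f,g_1,g_2,\dots)=(g_1,\dots,g_j)$ and $H_j=q_j(F)$, and let $p_j$ delete the last entry. This is a tower satisfying (2), and $H_j^{(\omega^\xi)}=\emptyset$ by Proposition 1.1.

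By Proposition 2.3, $X$ embeds isometrically into the space $E$ of the tower. In particular $E$ is infinite dimensional, and Proposition 2.2 gives the remaining assertions. $\square$

*Proof of the Corollary.* Parts a) and b) follow from Theorem A and Theorem 1.4 1).

For c), quotients of $c_0$ embed into $c_0$ by [JZ], and so they are $c_0$-saturated. If $C(K)$ is not isomorphic to $c_0$, then by Theorem 1.2, $K$ is homeomorphic to $[0,\gamma]$ with $\gamma\ge\omega^\omega$. Hence $C(\omega^\omega)$ is a quotient of $C(K)$. By b), some quotient of $C(K)$ contains $\ell_2$. $\square$

## §4. A universal quotient

Here we prove Theorem B a). Fix $1\le\xi<\omega_1$ and finite sets $\Gamma_1\subseteq\Gamma_2\subseteq\cdots$ whose union is $[0,\omega^\xi)$. We need a variant of the Schreier classes.

**Definition 4.1.** For $j\ge1$, the family $\mathcal S_j$ consists of $\emptyset$ and of all sets $\{t_1<\dots<t_m\}\subseteq\mathbb N$ for which there are ordinals $\theta_1>\dots>\theta_m$ with
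$$\theta_i\in\Gamma_{t_i}\cup\{\omega^\xi,\omega^\xi+1,\dots,\omega^\xi+j\}\qquad(i\le m).$$

If $\xi=1$ and $\Gamma_t=\{0,\dots,t-1\}$, the sets obtained using finite ordinals only are those with $m\le t_1$. They form the usual Schreier class.

**Lemma 4.2.** *$\mathcal S_j$ is compact in $2^{\mathbb N}$, and $\mathcal S_j^{(\omega^\xi+\omega)}=\emptyset$.*

*Proof.* For nonempty $G\in\mathcal S_j$ let $o(G)$ be the largest possible value of the last ordinal $\theta_m$; there are only finitely many choices. Put $o(\emptyset)=\omega^\xi+j+1$.

The family is hereditary, and $o(G')<o(G)$ whenever $G$ is a proper initial segment of $G'\in\mathcal S_j$. So no infinite set has all its finite subsets in $\mathcal S_j$, and therefore $\mathcal S_j$ is closed. Each $G\in\mathcal S_j$ has a neighborhood consisting of sets of which $G$ is an initial segment. It follows by induction that $o\ge\alpha$ on $\mathcal S_j^{(\alpha)}$. $\square$

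We now define a tower. Let $F$ be the set of sequences $u=((\lambda_t,a_t))_{t\ge1}$, with $\lambda_t\in\{1,\dots,t\}\cup\{\infty\}$ and $a_t\in\{1,\dots,t\}$, such that
$$\Lambda_j(u):=\{t:\lambda_t\le j\}\in\mathcal S_j\qquad\text{for all }j .$$
By Lemma 4.2, $F$ is a closed subset of a product of finite sets. Let $u|t$ denote the first $t$ terms of $u$, and let $T$ be the countable set of all such finite sequences. Put
$$q_j(u)=\{u|t:\ t\in\Lambda_j(u)\}\in2^T,\qquad H_j=q_j(F).$$
The map $q_j$ is continuous and its values are finite sets, so $H_j$ is countable and compact. Let $p_j$ delete from $q_{j+1}(u)$ those $u|t$ with $\lambda_t=j+1$. This completes the definition of the tower. Call its space $E$.

There are finitely many elements of $T$ of each length. So the map $q_j(u)\mapsto\Lambda_j(u)$ from $H_j$ to $\mathcal S_j$ is continuous and finite-to-one. By induction it takes $H_j^{(\alpha)}$ into $\mathcal S_j^{(\alpha)}$, whence $H_j^{(\omega^\xi+\omega)}=\emptyset$.

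By Proposition 2.2, $E$ is a quotient of $C(\omega^{\omega^\xi+\omega})$. Since $\omega^\xi+\omega<\omega^{\xi+1}$, Theorem 1.2 shows that $E$ is isomorphic to a quotient $U_\xi$ of $C(\omega^{\omega^\xi})$. Once we know that $E$ is infinite dimensional, Proposition 2.2 also shows that $U_\xi^*$ is isomorphic to $\ell_1$. So the following proposition completes the proof of Theorem B a).

**Proposition 4.3.** *Every separable $X$ with $Sz(X)\le\omega^\xi$ embeds into $E$.*

*Proof.* By Theorem 1.4 and a renorming we may assume that $X$ has a normalized, bimonotone, shrinking basis $(e_n)$. Let $B=B_{X^*}$ and $\varepsilon_j=\frac164^{-j}$. For $0\le m\le n\le\infty$ let
$$P_{m,n}x^*=\sum_{m<i\le n}x^*(e_i)e_i^* .$$
These projections have norm at most $1$, and $\|P_{m,\infty}x^*\|\to0$ as $m\to\infty$ for each $x^*$.

Let $D$ be the set of $x^*\in B$ with $x^*(e_n)\in2^{-n-2}\mathbb Z$ for all $n$. The set $P_{0,n}D$ is finite for every $n<\infty$. Every point of $\frac12B$ is within $\frac14$ of $D$, so
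$$\sup_{x^*\in D}|x^*(x)|\ge\tfrac14\|x\|\qquad(x\in X).$$
By Proposition 2.3 it is enough to find a weak$^*$ continuous $\varphi:F\to B$ that satisfies (2) and whose range contains $D$.

*Step 1. We block the basis.*

For $x^*\in D$, $j\ge1$ and $n\ge0$ consider the weak$^*$ compact set
$$C(j,n,x^*)=\{y^*\in B:\|P_{0,n}(y^*-x^*)\|\le\varepsilon_j\}.$$
It contains $x^*$, decreases with $n$, and depends on $x^*$ only through $P_{0,n}x^*$. By compactness there is a largest ordinal $\alpha=r(j,n,x^*)$ for which $s^\alpha_{\varepsilon_j}(B)$ meets this set, and $\alpha<\omega^\xi$. Call the intersection $M(j,n,x^*)$.

The set $M(j,n,x^*)$ is compact and misses $s_{\varepsilon_j}^{\alpha+1}(B)$. So it is covered by finitely many sets of diameter at most $\varepsilon_j$. Hence, for all large $m$, $\|P_{m,\infty}y^*\|\le2\varepsilon_j$ for every $y^*\in M(j,n,x^*)$.

We can therefore choose $0=n_0<n_1<\cdots$ such that
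$$\|P_{n_{k+1},\infty}y^*\|\le2\varepsilon_j\qquad\text{whenever }j\le k,\ x^*\in D,\ y^*\in M(j,n_k,x^*).$$
Only finitely many sets $M(j,n_k,x^*)$ are involved at each stage.

Write $r^j_k=r(j,n_k,x^*)$. This is nonincreasing in $k$, and
$$j\le k<l\ \text{ and }\ r^j_k=r^j_l\quad\Longrightarrow\quad\|P_{n_{k+1},n_l}x^*\|\le3\varepsilon_j.\tag{4}$$
Indeed, any $y^*\in M(j,n_l,x^*)$ then lies in $M(j,n_k,x^*)$ and satisfies $\|P_{0,n_l}(y^*-x^*)\|\le\varepsilon_j$.

*Step 2. We record where a functional moves.*

For $x^*\in D$ and $j,k\ge1$ put
$$\theta^j_k=\bigoplus_{i\le j}\big(r^i_k\oplus r^i_{k-1}\big),\qquad G_j(x^*)=\{1,\dots,j+1\}\cup\{k>j+1:\ \theta^j_k<\theta^j_{k-1}\}.$$
The ordinals $\theta^j_k$ are less than $\omega^\xi$, are nonincreasing in $k$, and depend on $x^*$ only through $P_{0,n_k}x^*$. For $k\ge2$ we have $\theta^j_k=\theta^j_{k-1}$ exactly when $r^i_k=r^i_{k-2}$ for all $i\le j$. Thus each $G_j(x^*)$ is finite and $G_j(x^*)\subseteq G_{j+1}(x^*)$.

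If an interval $\{p,\dots,k\}$ misses $G_j(x^*)$, then $p-2\ge j$ and $r^j_{p-2}=r^j_k$. So by (4),
$$\{p,\dots,k\}\cap G_j(x^*)=\emptyset\quad\Longrightarrow\quad\|P_{n_{p-1},n_k}x^*\|\le3\varepsilon_j.\tag{5}$$

Let $D_k=P_{n_{k-1},n_k}D$, a finite set. Choose $t_1<t_2<\cdots$ in $\mathbb N$ such that $t_k\ge|D_k|$ and $\Gamma_{t_k}$ contains all the ordinals $\theta^j_k$ that arise from $j\le k$ and $x^*\in D$. There are finitely many of these for each $k$. Then
$$\{t_k:k\in G_j(x^*)\}\in\mathcal S_j\qquad(j\ge1,\ x^*\in D).\tag{6}$$
To see this, assign the ordinals $\omega^\xi+j,\dots,\omega^\xi$ to $k=1,\dots,j+1$, and assign $\theta^j_k$ to each of the other $k\in G_j(x^*)$.

*Step 3. We define $\varphi$.*

Fix surjections $d_k:\{1,\dots,t_k\}\to D_k$. For $u=((\lambda_t,a_t))\in F$ put $z_k=d_k(a_{t_k})$. Call $k$ *admissible for $u$* if $\|\sum_{i\le k}z_i\|\le1$ and if, for all $j\ge1$ and $p\le k$,
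$$\lambda_{t_i}>j\ \text{ for all }p\le i\le k\quad\Longrightarrow\quad\Big\|\sum_{i=p}^kz_i\Big\|\le3\varepsilon_j .$$
Let $\varphi(u)$ be the weak$^*$ sum of the $z_k$ over those $k$ for which $1,\dots,k$ are all admissible. Then $\varphi(u)\in B$. Also $P_{0,n_k}\varphi(u)$ depends only on $u|t_k$, so $\varphi$ is weak$^*$ continuous.

Suppose that $q_j(u)=q_j(v)$. Then $\Lambda_j(u)=\Lambda_j(v)$. Let $t$ be the maximum of this set, or $0$ if it is empty. We have $u|t=v|t$. Let $p$ be least with $t_p>t$. Then $P_{0,n_{p-1}}\varphi(u)=P_{0,n_{p-1}}\varphi(v)$. By admissibility, both $P_{n_{p-1},\infty}\varphi(u)$ and $P_{n_{p-1},\infty}\varphi(v)$ have norm at most $3\varepsilon_j$. Hence $\|\varphi(u)-\varphi(v)\|\le6\varepsilon_j=4^{-j}$, which is (2).

Finally let $x^*\in D$. Choose $a_{t_k}$ with $d_k(a_{t_k})=P_{n_{k-1},n_k}x^*$, and put
$$\lambda_{t_k}=\min\{j:k\in G_j(x^*)\}\le k\le t_k .$$
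For all other $t$ put $(\lambda_t,a_t)=(\infty,1)$. The resulting sequence $u$ has $\Lambda_j(u)=\{t_k:k\in G_j(x^*)\}$, so $u\in F$ by (6). By (5) every $k$ is admissible for $u$. Thus $\varphi(u)=x^*$. $\square$

## §5. Subspaces not containing $c_0$

It remains to prove Theorem B b). We use a perturbation estimate of a familiar type; compare [La].

**Lemma 5.1.** *Let $R:Z\to Y$ be a nonzero operator between separable spaces, and let $L\subseteq R^*(B_{Y^*})+\delta B_{Z^*}$ be weak$^*$ compact. If $\varepsilon>4\delta$ and $\eta=(\varepsilon/2-2\delta)/\|R\|$, then for all $\alpha$,*
$$s^\alpha_\varepsilon(L)\subseteq R^*\big(s^\alpha_\eta(B_{Y^*})\big)+\delta B_{Z^*}.$$

*Proof.* We use induction on $\alpha$. Limit stages follow from weak$^*$ compactness.

Let $z^*\in s^{\alpha+1}_\varepsilon(L)$. There are $z_n^*\in s^\alpha_\varepsilon(L)$ converging weak$^*$ to $z^*$ with $\|z_n^*-z^*\|>\varepsilon/2$. Write $z_n^*=R^*y_n^*+v_n^*$, where $y_n^*\in s^\alpha_\eta(B_{Y^*})$ and $\|v_n^*\|\le\delta$. After passing to a subsequence, $y_n^*\to y^*$ and $v_n^*\to v^*$ weak$^*$. Then $z^*=R^*y^*+v^*$ and $\|y_n^*-y^*\|>\eta$ for all $n$. Hence $y^*\in s^{\alpha+1}_\eta(B_{Y^*})$. $\square$

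*Proof of Theorem B b).* Put $\Omega=\omega^{\omega^\xi}$. We may assume that $X=Z/N$ with $Z\subseteq C(\Omega)$. Let $Q:Z\to X$ be the quotient map. Choose ordinals $\gamma_n\uparrow\Omega$ and put $K_n=[0,\gamma_n]\cup\{\Omega\}$. This space is homeomorphic to $[0,\gamma_n+1]$, so $Sz(C(K_n))\le\omega^\xi$ by Theorem 1.4.

*Claim. For every $\delta>0$ there is $n$ such that*
$$\|Qz\|\le\delta\|z\|+n\|z|_{K_n}\|\qquad(z\in Z).$$

Otherwise there are norm one vectors $z_n\in Z$ with $\|Qz_n\|>\delta$ and $\|z_n|_{K_n}\|<1/n$. By continuity at $\Omega$, the set $\{|z_n|\ge1/n\}$ lies in an interval $(\gamma_n,\gamma_{n'}]$ with $n'>n$. Choose indices $n_k\ge2^k$ for which these intervals are disjoint. Then $\sum_k|z_{n_k}|\le2$ pointwise, so $\sum_kQz_{n_k}$ is weakly unconditionally Cauchy. In a space not containing $c_0$ every such series converges [BP1]. This contradicts $\|Qz_{n_k}\|>\delta$, and the claim follows.

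Let $\varepsilon>0$ and $\delta=\min\{\varepsilon/8,1/2\}$. Take $n$ from the claim and define $R:Z\to C(K_n)$ by $Rz=nz|_{K_n}$. Since $\|Q\|=1>\delta$, we have $R\ne0$. By the Hahn–Banach theorem,
$$Q^*(B_{X^*})\subseteq R^*(B_{C(K_n)^*})+\delta B_{Z^*}.$$
Lemma 5.1 gives $s_\varepsilon^{\omega^\xi}(Q^*B_{X^*})=\emptyset$. Since $Q^*$ is an isometry and a weak$^*$ homeomorphism of $B_{X^*}$ onto its image, $s_\varepsilon^{\omega^\xi}(B_{X^*})=\emptyset$. Thus $Sz(X)\le\omega^\xi$. $\square$

**Remark 5.2.** The hypothesis on $c_0$ cannot be dropped, since $C(\omega^{\omega^\xi})$ itself has Szlenk index $\omega^{\xi+1}$ [Sa].
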